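\documentclass[11pt,reqno]{amsart}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist[itemize]{leftmargin=2.5em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\newcommand{\erh}{Erd\H{o}s--Hajnal}
\newcommand{\gas}{Gy\'arf\'as--Sumner}
\newcommand{\cG}{\mathcal G}

\begin{document}
\title{On high-chromatic complete pairs in $P_5$-free graphs: a short proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a graph with clique number $w\ge2$ and no induced five-vertex path. Nguyen proved that $G$ has a complete pair $(A,B)$ with $\chi(A)\ge w^{-O(1)}\chi(G)$ and $\chi(B)\ge\Omega(\chi(G))$, deduced that $\chi(G)\le w^{O(\log w/\log\log w)}$, and later obtained a polynomial bound. These proofs rest on the \erh{} property of the five-vertex path. We give a short argument from first principles showing that
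\[\chi(G)\le w^{16}.\]
All three results follow at once, and so does the \erh{} property itself.
\end{abstract}
\maketitle

\section{Introduction}

We consider finite graphs without loops or parallel edges, and write $\abs G$, $\chi(G)$, and $\omega(G)$ for the order, chromatic number, and clique number of $G$. A set of vertices is identified with the subgraph it induces, and connected sets are nonempty. The neighbourhood of a vertex $v$ is $N(v)$, and $N[v]:=N(v)\cup\{v\}$. For $A\subseteq V(G)$, the set $N(A)$ consists of the vertices outside $A$ with a neighbour in $A$. Two disjoint sets form a {\em complete} pair if all edges between them are present, an {\em anticomplete} pair if none is, and a {\em pure} pair in either case. A graph is {\em $H$-free} if none of its induced subgraphs is isomorphic to $H$, and $P_k$ is the path on $k$ vertices. Logarithms are to base two.

Gy\'arf\'as~\cite{gy75} and Sumner~\cite{sumner} conjectured that excluding a forest bounds $\chi$ by a function of $\omega$. The polynomial form of their conjecture reads:

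\begin{conjecture}[Polynomial \gas]
Each forest $T$ has a constant $d$ such that $\chi(G)\le\omega(G)^d$ whenever $G$ is $T$-free.
\end{conjecture}

For $T=P_5$, the known bounds were exponential~\cite{gy87,ghm,elmm} until Scott, Seymour, and Spirkl~\cite{sss} proved $\chi(G)\le w^{\log w}$ for clique number $w\ge3$. Nguyen~\cite{pure} improved this as follows.

\begin{theorem}[Nguyen]\label{thm:loglog}
For some constant $d\ge1$, if $G$ is $P_5$-free and $\omega(G)\le w$ where $w\ge3$, then $\chi(G)\le w^{d\log w/\log\log w}$.
\end{theorem}

He derived it from the main theorem of~\cite{pure}, which we state next. (That paper also has separate results on brooms, which we do not treat.)

\begin{theorem}[Nguyen]\label{thm:pair}
For some constant $b\ge3$, if $G$ is $P_5$-free and $\omega(G)=w\ge2$, then $G$ has a complete pair $(A,B)$ with $\chi(A)\ge w^{-b}\chi(G)$ and $\chi(B)\ge2^{-b}\chi(G)$.
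\end{theorem}

Afterwards Nguyen~\cite{poly} proved a polynomial bound for $P_5$-free graphs, and Huang and Zhou~\cite{hz} extended this to $P_7$-free graphs. Each of~\cite{pure,poly,hz} combines a long argument with a difficult external input, namely that the graphs in question have a clique or stable set of polynomial size. For $P_5$, this {\em \erh{} property} is a theorem of Nguyen, Scott, and Seymour~\cite{nss}.

Our aim is a short proof that needs no external input. It is convenient to prove a stronger statement, which provides a better induction hypothesis.

\begin{theorem}\label{thm:main}
Every $P_5$-free graph $G$ satisfies $\chi(G)\le\omega(G)^{16}$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:loglog} and~\ref{thm:pair}, assuming Theorem~\ref{thm:main}]
We take $b=d=16$. Theorem~\ref{thm:loglog} holds because $0<\log\log w\le\log w$ for $w\ge3$. For Theorem~\ref{thm:pair}, choose $v$ with $\chi(N(v))$ maximum, and let $A:=\{v\}$ and $B:=N(v)$. Then $\chi(A)=1\ge w^{-16}\chi(G)$, and $\chi(B)\ge\frac13\chi(G)$ by Lemma~\ref{lem:gy} below.
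\end{proof}

By taking a largest colour class, we also see that every $P_5$-free graph $G$ has a clique or stable set of size at least $\abs G^{1/17}$. Thus the theorem of~\cite{nss} becomes a corollary.

The proof of Theorem~\ref{thm:main} turns on Lemma~\ref{lem:key}: if the nonneighbourhood of some vertex has large chromatic number, then there are a few vertices whose common neighbourhood has substantially smaller clique number. This quickly settles two cases: when all nonneighbourhoods have small chromatic number, and when no two large cliques are anticomplete. A general graph is reduced to the second case by deleting cutsets that fall under the first.

Several ingredients come from earlier work. The closest to Lemma~\ref{lem:key} is the quadratic bound of Chen, Wu, and Xu~\cite{cwx} for graphs excluding both $P_5$ and the five-cycle. They consider a minimal high-chromatic module of a nonneighbourhood, partition vertices into modules, and reserve colours for these modules by means of a clique; indexing colours by a clique goes back to Wagon~\cite{wagon}. Picking a vertex from each minimal large module and passing to common neighbours appears in~\cite{hz}, as does sorting vertices by whether their neighbourhood or nonneighbourhood has small chromatic number. Graphs with low-chromatic nonneighbourhoods were introduced in~\cite{pure} under the name {\em colourful}. The reduction to them along cutsets follows~\cite{pure,poly}, and our cores in Section~\ref{sec:anti} are a pared-down form of the terminal partitions used there; see also~\cite{sss}. What we add is to measure modules by the ratio $\chi/\omega$ and to count the minimal ones against a single clique. This removes the need for the \erh{} property, and the rest is then handled by a doubling induction on the size of anticomplete cliques.

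Section~\ref{sec:basic} proves the elementary facts we need, Section~\ref{sec:key} contains Lemma~\ref{lem:key} and the colourful case, and Section~\ref{sec:anti} completes the proof.

\section{Basic facts}\label{sec:basic}

\subsection{Excluding $P_5$}

A vertex outside a set $A$ is {\em mixed} on $A$ if it has both a neighbour and a nonneighbour there. If $A$ is connected, such a vertex is adjacent to exactly one end of some edge of $A$. A {\em module} of a graph $D$ is a nonempty set $M\subseteq V(D)$ on which no vertex of $D\setminus M$ is mixed. The first two lemmas are standard.

\begin{lemma}\label{lem:mixed}
If $A,B$ are anticomplete connected sets in a $P_5$-free graph, then each vertex of $N(A)\cap N(B)$ is complete to $A$ or to $B$.
\end{lemma}
\begin{proof}
A vertex mixed on both sets forms an induced $P_5$ with an edge of $A$ and an edge of $B$.
\end{proof}

\begin{lemma}\label{lem:module}
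Let $av$ be an edge of a $P_5$-free graph $G$, and let $D:=G\setminus N[a]$. Then each component of $D\setminus N(v)$ is a module of $D$.
\end{lemma}
\begin{proof}
Suppose that $z\in D$ is mixed on such a component $C$. Then $z\in N(v)$, and $C$ has an edge $xy$ with $z$ adjacent to $x$ and not to $y$. So $a\text-v\text-z\text-x\text-y$ is an induced $P_5$, a contradiction.
\end{proof}

The next bound is usually obtained from the Gy\'arf\'as path argument~\cite{gy87,ghm}.

\begin{lemma}\label{lem:gy}
Let $k\ge1$. If $G$ is $P_5$-free and $\chi(N(v))\le k$ for all $v\in V(G)$, then $\chi(G)\le3k$.
\end{lemma}
\begin{proof}
Assume that $G$ is connected, and fix a vertex $a$. Let $D$ be a component of $G\setminus N[a]$, and let $v\in N(a)$ have a neighbour in $D$. For each component $C$ of $D\setminus N(v)$, some vertex of $D\setminus C$ has a neighbour in $C$, and is complete to $C$ by Lemma~\ref{lem:module}; so $\chi(C)\le k$. Hence $\chi(D)\le2k$. It follows that $\chi(G\setminus N(a))\le2k$, which proves Lemma~\ref{lem:gy}.
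\end{proof}

\subsection{Partitions into modules}

Two disjoint modules form a pure pair, and the union of two intersecting modules is a module. Given $\lambda\ge1$, an {\em atom} of a graph is an inclusion-minimal module $M$ with $\chi(M)>\lambda\,\omega(M)$. A module is {\em light} if it contains no atom. Thus singletons are light, and every light module $P$ has $\chi(P)\le\lambda\,\omega(P)$.

\begin{lemma}\label{lem:atoms}
For every graph and every $\lambda\ge1$, the atoms are connected and pairwise disjoint, and the maximal light modules partition the vertex set.
\end{lemma}
\begin{proof}
Say that a set {\em splits} if it is the union of a pure pair of nonempty sets. No atom splits. Indeed, both parts would be modules with $\chi\le\lambda\omega$, and this inequality passes to their union, since $\chi$ and $\omega$ both add over a complete pair and both take the maximum over an anticomplete pair. In particular, atoms are connected.

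Let $A,B$ be modules that {\em overlap}, meaning that they meet and neither contains the other. If $x\in A\setminus B$, $y\in A\cap B$, and $z\in B\setminus A$, then $xy$ is an edge if and only if $xz$ is, and $xz$ is an edge if and only if $yz$ is. Changing one of $x,y,z$ at a time shows that $A\setminus B$, $A\cap B$, $B\setminus A$ are pairwise complete or pairwise anticomplete. So $A$, $B$, and $A\cup B$ all split. Hence no atom overlaps a module, and distinct atoms are disjoint.

Finally, suppose that distinct maximal light modules $A,B$ meet. Then they overlap, and the module $A\cup B$ contains an atom $M$. Since $M$ lies in neither of $A,B$, it meets both, and so contains both. But then $M=A\cup B$ splits, a contradiction. This proves Lemma~\ref{lem:atoms}.
\end{proof}

\section{Colouring nonneighbourhoods}\label{sec:key}

We prove Theorem~\ref{thm:main} by induction on the clique number; it is trivial for edgeless graphs. From now on, fix an integer $w\ge2$, let $\cG$ be the class of $P_5$-free graphs with clique number at most $w$, and assume that
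\begin{equation}\label{eq:ind}
\chi(F)\le\omega(F)^{16}\qquad\text{for all $F\in\cG$ with $\omega(F)<w$.}
\end{equation}

\subsection{Reducing the clique number}

Here is the main lemma. Its proof uses one clique twice, first to count atoms and then to colour light modules.

\begin{lemma}\label{lem:key}
Let $t\in\{2,\ldots,w\}$ and $G\in\cG$, and let $a\in V(G)$ satisfy $\chi(G\setminus N(a))>3w(t-1)^{15}$. Then there are sets $M_1,\ldots,M_m\subseteq V(G)\setminus N[a]$, possibly with $m=0$, such that:
\begin{itemize}
\item $m+1\le4(w/t)^2$, and $\omega(M_i)\ge t$ for each $i$; and
\item the set $X:=N(a)\cap N(M_1)\cap\cdots\cap N(M_m)$ satisfies $\omega(X)\le\omega(G)-t/2$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\lambda:=(t-1)^{15}$ and $D:=G\setminus N[a]$, so that $\chi(D)>3w\lambda$. By \eqref{eq:ind}, every set with clique number less than $t$ satisfies $\chi\le\lambda\omega$. So every atom of $D$ has clique number at least $t$. Let $M_1,\ldots,M_m$ be distinct atoms of $D$, with $m$ maximum subject to $m\le\lceil2(w/t)^2\rceil$. Since $t\le w$, the first bullet holds.

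Suppose that $X$ has a clique $K$ with $\abs K>\omega(G)-t/2$. For $U\subseteq D$, let $K(U)$ be the set of vertices of $K$ with a nonneighbour in $U$. As $K\setminus K(U)$ is complete to $U$, we have $\omega(U)+\abs K-\abs{K(U)}\le\omega(G)$, and so
\begin{equation}\label{eq:swap}
\abs{K(U)}>\omega(U)-t/2.
\end{equation}

\begin{claim}\label{claim:all}
$M_1,\ldots,M_m$ are all the atoms of $D$.
\end{claim}
\begin{subproof}
Since $K\subseteq X$, every vertex of $K(M_i)$ is mixed on $M_i$; and $\abs{K(M_i)}>t/2$ by \eqref{eq:swap}. By Lemma~\ref{lem:atoms}, the atoms are connected and any two form a pure pair. So by Lemma~\ref{lem:mixed}, the atoms on which a given vertex is mixed are pairwise complete, and there are at most $w/t$ of them. Double counting gives $mt/2<w\cdot w/t$. Thus $m<2(w/t)^2$, and the claim follows from the maximality of $m$.
\end{subproof}

Partition $D$ into its maximal light modules, which we call {\em parts}.

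\begin{claim}\label{claim:disjoint}
If distinct parts $P,P'$ are joined by an edge, then $K(P)\cap K(P')=\emptyset$.
\end{claim}
\begin{subproof}
Suppose that $v$ belongs to both sets. As $P$ is complete to $P'$, some component $C$ of $D\setminus N(v)$ meets both $P$ and $P'$. By Lemma~\ref{lem:module}, $C$ is a module of $D$. It is light, because $v$ has a neighbour in every atom by Claim~\ref{claim:all}. So $C$ lies within one part, a contradiction.
\end{subproof}

Give each vertex of $K$ its own set of $2\lambda$ colours. A part $P$ with $\omega(P)\le2\abs{K(P)}$ has $\chi(P)\le2\lambda\abs{K(P)}$, and we colour it with the colours belonging to $K(P)$. By Claim~\ref{claim:disjoint}, this properly colours the union of all such parts with at most $2w\lambda$ colours.

Let $R$ be the union of the other parts. Let $P_1,\ldots,P_r$ be the parts meeting some fixed maximum clique of $R$, and let $U$ be their union. These parts are pairwise complete, so \eqref{eq:swap} gives
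\[\omega(U)=\sum_{j=1}^r\omega(P_j)\ge2\sum_{j=1}^r\abs{K(P_j)}\ge2\abs{K(U)}>2\omega(U)-t.\]
Hence $\omega(R)=\omega(U)<t$, and so $\chi(R)\le\lambda\,\omega(R)\le w\lambda$. Altogether $\chi(D)\le3w\lambda$, a contradiction. This proves Lemma~\ref{lem:key}.
\end{proof}

\subsection{Colourful graphs}

When all nonneighbourhoods have small chromatic number, passing to a common neighbourhood costs few colours, and we can iterate Lemma~\ref{lem:key}.

\begin{lemma}\label{lem:dense}
Let $t\in\{1,\ldots,w\}$, and let $G\in\cG$ satisfy $\chi(G\setminus N(v))\le3wt^{15}$ for all $v\in V(G)$. Then $\chi(G)\le24w^3t^{12}\omega(G)$.
\end{lemma}
\begin{proof}
We use induction on $t+\abs G$. The sets $V(G)\setminus N(v)$, for $v$ in a maximum clique, cover $V(G)$; this settles the case $t=1$. Let $t\ge2$. We may assume that some vertex $a$ has $\chi(G\setminus N(a))>3w(t-1)^{15}$, since otherwise we can replace $t$ by $t-1$. Apply Lemma~\ref{lem:key}, pick $u_i\in M_i$ for each $i$, and let $F$ be the common neighbourhood of $a,u_1,\ldots,u_m$. Then $\omega(F)\le\omega(G)-t/2$, and so by induction
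\[\chi(G)\le(m+1)\cdot3wt^{15}+\chi(F)\le12w^3t^{13}+24w^3t^{12}\bigl(\omega(G)-t/2\bigr)=24w^3t^{12}\omega(G).\]
This proves Lemma~\ref{lem:dense}.
\end{proof}

\section{Anticomplete pairs of cliques}\label{sec:anti}

Let $\pi(G)$ be the largest $k\ge0$ such that $G$ has two anticomplete cliques of size $k$. So if $(A,B)$ is an anticomplete pair and $\omega(A)>\pi(G)$, then $\omega(B)\le\pi(G)$.

\subsection{Excluding two large anticomplete cliques}

A single application of Lemma~\ref{lem:key} at each vertex handles graphs with $\pi$ small.

\begin{lemma}\label{lem:base}
If $G\in\cG$ and $\pi(G)\le2w/3$, then $\chi(G)\le w^{16}/3$.
\end{lemma}
\begin{proof}
Let $s:=\lfloor2w/3\rfloor$, so that $1\le s<w$. Let $Z$ be the set of vertices $a$ with $\chi(G\setminus N(a))>3ws^{15}$. Lemma~\ref{lem:dense} gives $\chi(G\setminus Z)\le24w^4s^{12}$.

For $a\in Z$, apply Lemma~\ref{lem:key} with $t:=s+1>2w/3$. Then $N(a)$ is the union of the $m+1\le9$ sets $X,N(a)\setminus N(M_1),\ldots,N(a)\setminus N(M_m)$. Each has clique number at most $s$: the first because $w-t/2<2w/3$, and the others because $\omega(M_i)>s\ge\pi(G)$. So $\chi(N(a))\le9s^{16}$ by \eqref{eq:ind}, and Lemma~\ref{lem:gy} gives $\chi(Z)\le27s^{16}\le6w^4s^{12}$. Therefore
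\[\chi(G)\le30w^4s^{12}\le30(2/3)^{12}w^{16}\le w^{16}/3.\]
This proves Lemma~\ref{lem:base}.
\end{proof}

\subsection{Cutting around a core}

Let $Q,Q'$ be nonempty anticomplete cliques in a connected graph $F$. A {\em minimal separator} of $Q,Q'$ is an inclusion-minimal set $S\subseteq V(F)\setminus(Q\cup Q')$ such that $Q,Q'$ lie in different components $A,B$ of $F\setminus S$; we call $A,B$ its {\em sides}. Then $S$ is nonempty, and by minimality $S\subseteq N(A)\cap N(B)$.

\begin{lemma}\label{lem:double}
Let $x$ be an integer with $1\le x\le2w/3$. If $G\in\cG$ and $\pi(G)\le w-x$, then $\chi(G)\le(w-x)w^{15}$.
\end{lemma}
\begin{proof}
We use downward induction on $x$. Lemma~\ref{lem:base} covers the case $x>w/3$, so assume $x\le w/3$. Let $t:=2x\le2w/3$ and $L:=(w-t)w^{15}$. For every $U\subseteq V(G)$,
\begin{equation}\label{eq:easy}
\chi(U)\le L\qquad\text{if $\pi(U)\le w-t$ or $\omega(U)\le w-x$.}
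\end{equation}
The first case is the induction hypothesis. The second follows from \eqref{eq:ind}, because $3x\le w$ implies $(w-x)^3\le(w-2x)w^2$. In particular, we may assume $\omega(G)>w-x$.

Call a set {\em big} if it is connected and has clique number more than $w-t$. The set of vertices complete to a given big set has clique number less than $t$. So by Lemma~\ref{lem:mixed} and \eqref{eq:ind},
\begin{equation}\label{eq:sep}
\chi(N(A)\cap N(B))\le2t^{16}\qquad\text{for all anticomplete big sets $A,B$.}
\end{equation}

A {\em core} is a connected set $D$ with $\omega(D)>w-x$ such that each vertex of $N(D)$ has a neighbour in some big set anticomplete to $D$. A component of $G$ with largest clique number is a core. Let $D$ be an inclusion-minimal core, let $Y:=N(D)$, and let $R:=V(G)\setminus(D\cup Y)$. Since $R$ is anticomplete to $D$ and $\pi(G)\le w-x$, we have $\omega(R)\le w-x$; so $\chi(R)\le L$ by \eqref{eq:easy}.

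\begin{claim}\label{claim:boundary}
$\chi(Y)\le24w^4t^{12}$.
\end{claim}
\begin{subproof}
Each big component $B$ of $R$ has $N(B)\subseteq N(D)$, and so $\chi(N(B))\le2t^{16}$ by \eqref{eq:sep}. These sets $N(B)$ cover $Y$, because $D$ is a core.

Let $v\in Y$, and let $a$ be a neighbour of $v$ in a big component $A$ of $R$. Let $C$ be a component of $Y\setminus(N(A)\cup N(v))$, and choose a big component $B$ of $R$ such that $N(B)$ meets $C$; then $B\ne A$. Suppose that $C\not\subseteq N(B)$. Then $C$ has an edge $uu'$ where $u$ has a neighbour $b\in B$ and $u'\notin N(B)$. There are two cases:
\begin{itemize}
\item If $v\in N(B)$, let $P$ be an induced path from $v$ to $u$ with interior in $B$. Then $a\text-P\text-u'$ is an induced path.
\item If $v\notin N(B)$, let $P$ be an induced path from $v$ to $u$ with interior in $D$. Then $a\text-P\text-b$ is an induced path.
\end{itemize}
As $u,v$ are distinct and nonadjacent, either path has at least five vertices, a contradiction. So $C\subseteq N(B)$, and $\chi(C)\le2t^{16}$. Since this holds for every such $C$,
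\[\chi(Y\setminus N(v))\le\chi(N(A))+2t^{16}\le4t^{16}\le3wt^{15}.\]
The claim now follows from Lemma~\ref{lem:dense} applied to $Y$.
\end{subproof}

\begin{claim}\label{claim:core}
There exists $S\subseteq D$ with $\chi(S)\le2t^{16}$ and $\chi(D\setminus S)\le L$.
\end{claim}
\begin{subproof}
If $\pi(D)\le w-t$, then $S=\emptyset$ works by \eqref{eq:easy}. Otherwise, let $S$ be a minimal separator in $D$ of two anticomplete cliques of size more than $w-t$. Its sides $A,B$ are big, so $\chi(S)\le2t^{16}$ by \eqref{eq:sep}. Let $D'$ be any component of $D\setminus S$; then $N(D')\subseteq Y\cup S$. Each vertex of $Y\cup S$ has a neighbour in a big set anticomplete to $D'$: for $Y$ this holds because $D$ is a core, and for $S$ we use one of $A,B$ different from $D'$. But $D'$ is not a core, by the minimality of $D$, and so $\omega(D')\le w-x$. Hence $\chi(D\setminus S)\le L$ by \eqref{eq:easy}.
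\end{subproof}

By Claims~\ref{claim:boundary} and~\ref{claim:core},
\[\chi(Y\cup S)\le26w^4t^{12}=52xw^4t^{11}\le52(2/3)^{11}xw^{15}\le xw^{15}.\]
The remaining vertices form the anticomplete sets $R$ and $D\setminus S$, each with chromatic number at most $L$. Thus $\chi(G)\le L+xw^{15}=(w-x)w^{15}$. This proves Lemma~\ref{lem:double}.
\end{proof}

It remains to close the induction on $w$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assuming \eqref{eq:ind}, we must show that $\chi(G)\le w^{16}$ for every connected $G\in\cG$. If $G$ had two anticomplete cliques of size $w$, then by Lemma~\ref{lem:mixed} any vertex in a minimal separator of them would be complete to one of them, contrary to $\omega(G)\le w$. So $\pi(G)\le w-1$, and Lemma~\ref{lem:double} with $x=1$ gives $\chi(G)\le(w-1)w^{15}$. This proves Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{cwx} R.~Chen, D.~Wu, and B.~Xu. A quadratic binding function for $(P_5,C_5)$-free graphs. arXiv:2612.22449, 2026.

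\bibitem{elmm} L.~Esperet, L.~Lemoine, F.~Maffray, and G.~Morel. The chromatic number of $\{P_5,K_4\}$-free graphs. {\em Discrete Math.}, 313:743--754, 2013.

\bibitem{ghm} S.~Gravier, C.~T. Ho\`ang, and F.~Maffray. Coloring the hypergraph of maximal cliques of a graph with no long path. {\em Discrete Math.}, 272:285--290, 2003.

\bibitem{gy75} A.~Gy\'arf\'as. On Ramsey covering-numbers. In {\em Infinite and Finite Sets, Vol.~II}, pages 801--816. North-Holland, 1975.

\bibitem{gy87} A.~Gy\'arf\'as. Problems from the world surrounding perfect graphs. {\em Zastos. Mat.}, 19:413--441, 1987.

\bibitem{hz} S.~Huang and Y.~Zhou. Polynomial $\chi$-boundedness of $P_7$-free graphs. arXiv:2612.34094, 2026.

\bibitem{pure} T.~H. Nguyen. On polynomially high-chromatic pure pairs. arXiv:2504.21127, 2025.

\bibitem{poly} T.~H. Nguyen. Polynomial $\chi$-boundedness for excluding $P_5$. arXiv:2512.24907, 2025.

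\bibitem{nss} T.~Nguyen, A.~Scott, and P.~Seymour. Induced subgraph density. VII. The five-vertex path. arXiv:2312.15333, 2023.

\bibitem{sss} A.~Scott, P.~Seymour, and S.~Spirkl. Polynomial bounds for chromatic number. IV: A near-polynomial bound for excluding the five-vertex path. {\em Combinatorica}, 43:845--852, 2023.

\bibitem{sumner} D.~P. Sumner. Subtrees of a graph and the chromatic number. In {\em The Theory and Applications of Graphs}, pages 557--576. Wiley, 1981.

\bibitem{wagon} S.~Wagon. A bound on the chromatic number of graphs without certain induced subgraphs. {\em J. Combin. Theory Ser.~B}, 29:345--346, 1980.

\end{thebibliography}
\end{document}
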